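\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\Ot}{\widetilde O}
\newcommand{\cC}{\mathcal C}
\newcommand{\cK}{\mathcal K}
\newcommand{\cS}{\mathcal S}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\newcommand{\one}{\mathbf 1}
\newcommand{\val}{\operatorname{val}}
\newcommand{\gap}{\operatorname{gap}}
\newcommand{\fl}{\mathrm{fl}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Weighted $\ell_p$-Norm Flows in Nearly Linear Time\\ via Vertex Sparsification}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
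We give a randomized algorithm that solves smoothed $\ell_p$-norm flow problems, and their voltage counterparts, to $1/\mathrm{poly}(m)$ accuracy in $\Ot(pm)$ time on weighted undirected graphs with $m$ edges, for every $p\ge2$. As a consequence, weighted $\ell_p$-norm minimizing flows and $\ell_p$-norm semi-supervised learning can be solved to high accuracy in $m\,\mathrm{polylog}(m)$ time for every fixed $p\in(1,\infty)$, and more generally when $p$ and $1/(p-1)$ are polylogarithmic. For $p\ne2$ the best previous running time was $m^{1+o(1)}$, with an overhead larger than every power of $\log m$.

The algorithm is a recursive preconditioning scheme. Its main tool is a vertex sparsifier for mixed $\ell_2$ and $\ell_p$ objectives that shrinks a graph by a factor of about $k$, with a distortion that is only polylogarithmic in $m$ and $k$. We build it from R\"acke trees in which random edge deletions keep all embedding paths short.
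\end{abstract}

\section{Introduction}

Routing a demand through an undirected graph so as to minimize a norm of the flow generalizes three basic problems: transshipment ($\ell_1$), electrical flow ($\ell_2$), and maximum flow ($\ell_\infty$). Spielman and Teng~\cite{ST14} solved the $\ell_2$ case to \emph{high accuracy}, meaning error $1/\mathrm{poly}(m)$, in \emph{nearly linear} time, meaning $m\,\mathrm{polylog}(m)$.

For other norms, high accuracy has cost more. Kyng, Peng, Sachdeva and Wang~\cite{KPSW19} studied the smoothed $\ell_p$-norm flow problem
\[
\min_{B^\top f=b}\ \sum_e g_ef_e+r_ef_e^2+s_e|f_e|^p ,
\]
where $B$ is the edge-vertex incidence matrix. When all $s_e$ equal $1$, they solved it in time $2^{O(p^{3/2})}m^{1+O(1/\sqrt p)}$. The interior point method of Chen, Kyng, Liu, Peng, Probst Gutenberg and Sachdeva~\cite{CKL25} later gave time $m^{1+o(1)}$ with general weights. Its overhead is $\exp(\log^{\Omega(1)}m)$. To our knowledge, no nearly linear time high-accuracy algorithm was known for any fixed $p\in(1,\infty)$ other than $2$, even with unit weights.

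This paper gives such an algorithm for the whole range $1<p<\infty$, with arbitrary weights, for both flows and voltages. We state the results in Section~\ref{sec:results}, compare them with earlier work in Section~\ref{sec:related}, and outline the proof in Section~\ref{sec:overview}. Section~\ref{sec:open} describes what we do not achieve.

\subsection{Main Results and Applications}\label{sec:results}

Let $G=(V,E)$ have $m\ge2$ edges. Let $\cS$ be either its \emph{cycle space} $\cC=\ker B^\top$ or its \emph{cut space} $\cK=\operatorname{im}B$. Given $g,z^{(0)}\in\R^E$ and $r,s\in\R^E_{\ge0}$ with $r_e+s_e>0$, we consider
\begin{equation}\label{eq:problem}
\min_{z\in z^{(0)}+\cS}\ \val(z),\qquad \val(z)=\sum_e g_ez_e+r_ez_e^2+s_e|z_e|^p .
\end{equation}
For $\cS=\cC$ this is the flow problem above. For $\cS=\cK$ the variables are voltage differences. We write $\gap(z)=\val(z)-\mathrm{OPT}$.

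Running times count operations on real numbers, including powers, logarithms, rounding and random sampling. The notation $\Ot(X)$ means $X\log^{O(1)}X$ with absolute constants. Our algorithms succeed with probability $1-m^{-C}$ for any desired constant $C$.

\begin{theorem}[Smoothed $\ell_p$-norm flows and voltages]\label{thm:main}
Let $p\ge2$ and $0<\epsilon\le1/2$. Let $U\ge16$ bound all of $|g_e|$, $|z^{(0)}_e|$, $r_e$, $s_e$ and $1/(r_e+s_e)$. We can compute a feasible point $z$ of Problem~\eqref{eq:problem} with
\[
\gap(z)\le\epsilon\cdot\gap(z^{(0)})+1/U
\]
in time $\Ot\big(pm\log(1/\epsilon)+m\log\log U\big)$.
\end{theorem}

Taking $\cS=\cC$, $s=\one$, $U=2^{\mathrm{polylog}(m)}$ and $\epsilon=1/\mathrm{poly}(m)$ gives the guarantee of \cite[Theorem~1.1]{KPSW19} in time $\Ot(pm)$.

\subsubsection{$\ell_p$-Norm Flows}

For pure norms we obtain a relative error for every $p$, with no dependence on the weights.

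\begin{theorem}[$\ell_p$-norm flows and voltages]\label{thm:pure}
Let $1<p<\infty$, $0<\epsilon\le1/2$ and $s\in\R^E_{>0}$. We can minimize $\sum_es_e|z_e|^p$ over $z^{(0)}+\cS$ to within a factor $1+\epsilon$ in time
\[
\Ot\Big(\max\Big\{p,\frac1{p-1}\Big\}\,m\log\frac1\epsilon\Big).
\]
\end{theorem}

The smoothed objective can also be minimized for $p<2$.

\begin{corollary}\label{cor:small}
Let $1<p<2$, let $U$ be as in Theorem~\ref{thm:main}, and suppose that every nonzero $r_e$ and $s_e$ is at least $1/U$. Then Problem~\eqref{eq:problem} can be solved to additive error $1/U$ in time $\Ot((p-1)^{-2}m\log U)$.
\end{corollary}

\subsubsection{Semi-Supervised Learning on Graphs}

Here one minimizes $\sum_{e=uv}s_e|x_u-x_v|^p$ with $x$ prescribed on a set of labelled vertices. The feasible vectors $Bx$ form a translate of the cut space of the graph in which the labelled vertices are identified. So Theorem~\ref{thm:pure} applies for every $p\in(1,\infty)$.

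\subsubsection{Approximate Maximum Flow and Transshipment}

Setting $p=\Theta(\epsilon^{-1}\log m)$ in Theorem~\ref{thm:pure} gives $(1+\epsilon)$-approximate undirected maximum flow in time $\Ot(m/\epsilon)$, which is the bound of Sherman~\cite{She17}. Setting $p=1+\Theta(\epsilon/\log m)$ gives the same bound for transshipment.

\subsection{Related Work}\label{sec:related}

High-accuracy $\ell_p$ regression beyond interior point methods began with Bubeck, Cohen, Lee and Li~\cite{BCLL18} and with the iterative refinement of Adil, Kyng, Peng and Sachdeva~\cite{AKPS19,AKPS24}. After~\cite{KPSW19}, Adil and Sachdeva~\cite{AS20} made the dependence on $p$ linear. We use two of their devices: replacing large exponents by $\log m$, and doubling the exponent to find a starting point. Adil, Bullins, Kyng and Sachdeva~\cite{ABKS21} solved weighted flows in time $p(m^{1+o(1)}+|V|^{4/3+o(1)})$.

The almost-linear time framework of~\cite{CKL25} has since been simplified and extended~\cite{BCK24,KMPS26}, but its overhead remains $\exp(\log^{\Omega(1)}m)$. Nearly linear time was known at \emph{low} accuracy for maximum flow~\cite{Pen16,She17} and transshipment~\cite{Li20}, and at high accuracy for $\ell_2$ flow diffusion~\cite{CPW21}. Livne~\cite{Liv26} reports nearly linear scaling of a $p$-Laplacian solver in experiments.

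Our recursion follows the pattern of~\cite{ST14}. As in Peng~\cite{Pen16}, the number of recursive calls is independent of the size reduction. Our trees are a variant of those of R\"acke~\cite{Rac02}. Their construction adapts the one of R\"acke, Shah and T\"aubig~\cite{RST14}, which builds on~\cite{BKR03} and on the cut-matching game of Khandekar, Rao and Vazirani~\cite{KRV09}.

Ghaffari, Haeupler and Zuzic~\cite{GHZ21} showed that random partial tree embeddings can control congestion and length together, with polylogarithmic loss, in polynomial time. Faster constructions use length-constrained expanders~\cite{HRG22,HHL24,HJL25} and lose more than polylogarithmic factors. Our detours to terminals are a capacitated analogue of the distance subemulators of Andoni, Stein and Zhong~\cite{ASZ20}. The truncation in Lemma~\ref{lem:local} is modelled on the Calder\'on--Zygmund decomposition, as used for subspaces by Bourgain~\cite{Bou92}.

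\subsection{Overview}\label{sec:overview}

Iterative refinement reduces Problem~\eqref{eq:problem} to about $p\log(1/\epsilon)$ instances of one task: maximize a linear function, within a constant factor, over the vectors of $\cS$ that have mixed $\ell_2$ and $\ell_p$ norm at most one. This norm is smooth, so gradient steps turn a $\gamma$-approximate oracle for the task into a $2$-approximate one with $\mathrm{poly}(\gamma\log m)$ calls. Errors therefore do not accumulate along a recursion.

Given a parameter $k$, we choose a set $T$ of about $m/k$ terminals. With the terminals identified, the task becomes local and can be solved in time $m\,\mathrm{poly}(k\log m)$. We also build a graph $\cH$ with about $m/k$ edges that preserves the cost of every demand on $T$ within a polylogarithmic factor. The original task then reduces to polylogarithmically many local solves and solves on $\cH$. If $k$ is a sufficiently large power of $\log m$, the total work halves at each level. Section~\ref{sec:numerical} carries this out.

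To build $\cH$, in Section~\ref{sec:graph} we replace each edge by parallel edges with capacities and lengths. It then suffices to preserve congestion and total length together. Every flow between terminals can be cut into terminal-to-terminal walks with $O(k^2)$ edges, and we route these walks on shallow trees.

The difficulty, addressed in Section~\ref{sec:trees}, is to embed the trees back into $G$ along \emph{short} paths. A flow restricted to short paths need not saturate a cut, and the usual tree construction needs saturated cuts. We take a random level cut of the dual labels and delete its unsaturated edges. The short flow saturates what remains of the cut, while any fixed short walk is unlikely to lose an edge.

\subsection{Open Questions}\label{sec:open}

For fixed $p$, our running time is optimal up to logarithmic factors. The strongest statement one could hope for has only a polylogarithmic dependence on $p$, and we do not prove it. With $p=\mathrm{poly}(m)$, it would give exact maximum flow in nearly linear time for polynomially bounded integer capacities. Even a dependence of $p^{1-c}$ would improve the exponent of $1/\epsilon$ in~\cite{She17}.

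Our numerical methods need all exponents to lie on one side of $2$. Removing this restriction could lead to nearly linear time approximation of undirected minimum-cost flow. Finally, our power of $\log m$ is large, and we have not tried to reduce it.

\section{Preliminaries}\label{sec:prelims}

Graphs may have loops and parallel edges. Absolute values, products, quotients and inequalities of vectors are entrywise. The \emph{demand} of a flow $f$ is $B^\top f$. For $T\subseteq V$, let $G/T$ be $G$ with the vertices of $T$ identified. Its cycle and cut spaces are the orthogonal complements
\[
\cC_T=\{f: B^\top f\text{ is supported on }T\},\qquad \cK_T=\{Bx: x|_T=0\}.
\]
Until Appendix~\ref{app:small} we assume $p\ge2$. We always write $q=p/(p-1)$.

\subsection{Mixed Norm Instances}

\begin{definition}
An \emph{instance} $\cG$ consists of a graph, a partition $E=E'\sqcup E''$, weights $\omega\in\R^E_{>0}$, an exponent $p$, and a type. A \emph{flow instance} has $(\cS,\cS_T)=(\cC,\cC_T)$, and a \emph{voltage instance} has $(\cS,\cS_T)=(\cK,\cK_T)$. The norm of the instance and its dual are
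\[
\|z\|^2=\|(z/\omega)_{E'}\|_2^2+\|(z/\omega)_{E''}\|_p^2,\qquad
\|y\|_*^2=\|(\omega y)_{E'}\|_2^2+\|(\omega y)_{E''}\|_q^2 .
\]
\end{definition}

Let $J(z)$ be the gradient of $\frac12\|z\|^2$. Then $\|J(z)\|_*=\|z\|$ and $\ip{J(z)}z=\|z\|^2$. The standard smoothness of $\ell_p$ (see~\cite{BCL94}), applied to each of the two blocks, gives
\begin{equation}\label{eq:smooth}
\|z+\xi\|^2\le\|z\|^2+2\ip{J(z)}\xi+(p-1)\|\xi\|^2 .
\end{equation}

Flows are measured by $\|\cdot\|$ in a flow instance and by $\|\cdot\|_*$ in a voltage instance. Put $(w,\rho)=(\omega,p)$ in the first case and $(w,\rho)=(1/\omega,q)$ in the second. In both cases the norms of a flow and of a demand are
\[
\|f\|_\fl^2=\|(f/w)_{E'}\|_2^2+\|(f/w)_{E''}\|_\rho^2,\qquad
\|d\|_\cG=\min\{\|f\|_\fl:B^\top f=d\}.
\]
A demand that cannot be routed has infinite norm.

\subsection{Oracles and Projections}

For a subspace $\cS$, define
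\[
|g|_\cS=\max\{\ip gz:z\in\cS,\ \|z\|\le1\}=\min\{\|g'\|_*:g'\in g+\cS^\perp\}.
\]

\begin{definition}
A \emph{$\gamma$-oracle} for $\cS$ takes any $g$ and returns $z\in\cS$ with $\|z\|\le1$ and $\ip gz\ge|g|_\cS/\gamma$. We call $\ip gz$ the \emph{value} of the answer.
\end{definition}

Spanning forests give crude starting points. Ties among edges are always broken by one fixed order.

\begin{fact}\label{fact:Q}
There is a linear projection $Q$ onto $\cS$ with entries in $\{0,\pm1\}$ such that $Q_{e'e}\ne0$ implies $\omega_{e'}\ge\omega_e$. Both $Q$ and $Q^\top$ can be applied in time $\Ot(m)$. Moreover:
\begin{enumerate}
\item $\|Qz/\omega\|_1\le m^2\|z/\omega\|_\infty$, and so $\|Qz\|\le m^2\|z\|$;
\item $(I-Q)z$ is within a factor $m^2+1$ of the least norm in $z+\cS$;
\item $Q^\top g\in g+\cS^\perp$ and $\|Q^\top g\|_*\le m^2|g|_\cS$.
\end{enumerate}
\end{fact}
\begin{proof}
Take a maximum spanning forest for the weights $w$. Let column $e$ of the matrix $P$ be zero if $e$ is in the forest, and otherwise the unit circulation along $e$ and around its fundamental cycle. Then $P$ projects onto $\cC$, the matrix $I-P^\top$ projects onto $\cK$, and $P_{e'e}\ne0$ implies $w_{e'}\ge w_e$. Let $Q$ be the one with image $\cS$. The bound on its entries gives item~1, and items~2 and~3 follow from item~1.
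\end{proof}

\section{Numerical Methods}\label{sec:numerical}

\subsection{Iterative Refinement}

We use the following inequality from \cite[Section~2.1]{AKPS24}. For all real $x,\delta$ and all $p\ge2$,
\begin{equation}\label{eq:bregman}
\tfrac p8|x|^{p-2}\delta^2+2^{-p-1}|\delta|^p\le|x+\delta|^p-|x|^p-p|x|^{p-2}x\delta\le2p^2|x|^{p-2}\delta^2+p^p|\delta|^p .
\end{equation}
The next lemma recasts the refinement step of that paper in terms of oracles.

\begin{lemma}\label{lem:step}
Let $z$ be feasible for Problem~\eqref{eq:problem} and let $t>0$. One call to a $\gamma$-oracle, on an instance with at most $2m$ edges, either certifies $\gap(z)<t$ or yields a feasible point whose value is smaller by at least $t/(256\gamma^2p)$.
\end{lemma}
\begin{proof}
Put $y=-\nabla\val(z)$ and
\[
a(\xi)=\sum_e\big(r_e+\tfrac p8s_e|z_e|^{p-2}\big)\xi_e^2,\qquad a'(\xi)=2^{-p-1}\sum_es_e|\xi_e|^p .
\]
Give $\cS$ the norm $\|\xi\|^2=a(\xi)/t+(a'(\xi)/t)^{2/p}$. To make this an instance, replace each edge that has both terms by two edges, in series if $\cS=\cC$ and in parallel if $\cS=\cK$. This only repeats a coordinate of the vectors in $\cS$.

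Let $\xi^*$ be the step from $z$ to the optimum. If $\gap(z)\ge t$, then \eqref{eq:bregman} gives
\[
\ip y{\xi^*}\ge t+a(\xi^*)+a'(\xi^*)\ge\tfrac t2\|\xi^*\|,
\]
because $\|\xi\|\le2+(a(\xi)+a'(\xi))/t$. So an answer to $y$ of value below $t/(2\gamma)$ certifies $\gap(z)<t$.

Otherwise the answer $\xi$ has $\ip y\xi\ge t/(2\gamma)$ and $a(\xi)+a'(\xi)\le t$. Set $\theta=1/(64\gamma p)$. By \eqref{eq:bregman},
\[
\val(z+\theta\xi)-\val(z)\le-\theta\ip y\xi+16p\theta^2a(\xi)+2(2p\theta)^pa'(\xi)\le-\frac{\theta t}{2\gamma}+\frac{\theta t}{4\gamma}.
\]
The last step uses $px^{p-1}\le2x$ for $0\le x\le1/2$, with $x=2p\theta$.
\end{proof}

Halving $t$ after each certificate gives the following.

\begin{corollary}\label{cor:refine}
Given $z$ and a number $\Delta\ge\gap(z)$, we can reach gap at most $\epsilon\Delta$ with $O(\gamma^2p\log(1/\epsilon))$ such calls.
\end{corollary}

\subsection{Boosting an Oracle}

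The next lemma also applies to $\cS_T$, by passing to $G/T$.

\begin{lemma}\label{lem:boost}
Suppose we have a $\gamma$-oracle for $\cS$, and let $0<\delta\le1/4$. Each of the following takes $O(\gamma^2p\delta^{-2}\log m)$ calls, and $\Ot(m)$ further time per call.
\begin{enumerate}
\item[(a)] Answer a query as a $2$-oracle.
\item[(b)] Given $g$, find $g'\in g+\cS^\perp$ with $\|g'\|_*\le2|g|_\cS$.
\item[(c)] Given $z_0$, find $z\in z_0+\cS$ with $|J(z)|_\cS\le\delta\|z\|$. Such a $z$ is within a factor $(1-2\delta)^{-1}$ of the least norm in $z_0+\cS$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Let $\nu=|g|_\cS$. The function $\ip gz-\frac12\|z\|^2$ is at most $\nu^2/2$ on $\cS$. Start from $z=0$. Query $g-J(z)$, obtain $\xi$ of value $c$, and add $(c/p)\xi$ to $z$. By \eqref{eq:smooth} the function increases by at least $c^2/(2p)$. Among the first $\lceil16\gamma^2p\rceil$ iterates, the one with the smallest $c$ therefore has $|g-J(z)|_\cS\le\nu/4$. Since $|J(z)|_\cS=\|z\|$, it satisfies
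\[
\tfrac34\nu\le\|z\|\le\tfrac54\nu,\qquad \ip gz\ge\|z\|^2-\tfrac\nu4\|z\|\ge\tfrac\nu2\|z\| .
\]
Return $z/\|z\|$, or $0$ if $z=0$.

(b) Replace $g$ by $g-J(z)$, with $z$ as in (a), and repeat $\lceil\log_4(3m^2)\rceil$ times. The subtracted vectors have total dual norm at most $5\nu/3$. Let $g'$ be their sum plus $Q^\top$ applied to the final remainder. That last term has dual norm at most $\nu/3$.

(c) Start from $(I-Q)z_0$. While the query $J(z)$ returns $\xi$ of value $c>\delta\|z\|/\gamma$, subtract $(c/p)\xi$ from $z$. Each step multiplies $\|z\|^2$ by at most $1-\delta^2/(\gamma^2p)$, so Fact~\ref{fact:Q} bounds the number of steps. At the end, if $z^*$ has the least norm, then
\[
\|z\|^2=\ip{J(z)}{z^*}+\ip{J(z)}{z-z^*}\le\|z\|\|z^*\|+2\delta\|z\|^2.\qedhere
\]
\end{proof}

\subsection{Vertex Elimination}

An instance $\cH$ is an \emph{$\alpha$-sparsifier} of $(\cG,T)$, where $\alpha\ge1$, if it has the same type and exponent as $\cG$, its vertex set contains $T$, and
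\begin{equation}\label{eq:sparsifier}
\|d\|_\cH\le\|d\|_\cG\le\alpha\|d\|_\cH\qquad\text{for all $d$ supported on $T$.}
\end{equation}
We will not need explicit maps between flows in $\cG$ and flows in $\cH$.

\begin{lemma}\label{lem:eliminate}
Let $\cH$ be an $\alpha$-sparsifier of $(\cG,T)$ with at most $m$ edges. Suppose we have $2$-oracles for $\cS_T$ and for $\cH$. Then we have a $2$-oracle for $\cS$ that makes $(\alpha p\log m)^{O(1)}$ calls to them and spends $\Ot(m)$ further time per call.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:boost}(a) it suffices to give a $40\alpha$-oracle. Let $g$ be the query and $\nu=|g|_\cS$. A vector $x$ on the vertices of $\cH$ is transferred to $V$ by keeping its entries on $T$ and putting zero elsewhere.

\medskip\noindent\emph{Voltage instances.}
Let $\nu_T=|g|_{\cK_T}$. Lemma~\ref{lem:boost}(b) gives $g'$ with $g-g'\in\cC_T$ and $\|g'\|_*\le2\nu_T$. The demand $d=B^\top(g-g')$ is supported on $T$, and $\|d\|_\cG=|g-g'|_\cK\ge\nu-2\nu_T$. Query $\cH$ with any flow of demand $d$. This gives voltages $x$ with $\|B_\cH x\|\le1$ and $\ip dx\ge\|d\|_\cH/2$.

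By duality and \eqref{eq:sparsifier}, the least norm in $Bx+\cK_T$ is
\[
\max\{\ip x{B^\top f}:f\in\cC_T,\ \|f\|_*\le1\}\le1 .
\]
So Lemma~\ref{lem:boost}(c) finds $z\in Bx+\cK_T$ with $\|z\|\le2$, and
\[
\ip gz=\ip dx+\ip{g'}z\ge\frac\nu{2\alpha}-5\nu_T .
\]
If $\nu_T\le\nu/(20\alpha)$, then $z/2$ has value at least $\nu/(8\alpha)$. Otherwise the oracle for $\cK_T\subseteq\cK$ attains $\nu/(40\alpha)$. We return the better of the two answers.

\medskip\noindent\emph{Flow instances.}
There are three steps. Each uses the fact that $\|B^\top f\|_\cH\le\|f\|$ for $f\in\cC_T$.

\smallskip\noindent\emph{Step 1: voltages.}
Given a routable demand $d$ on $T$ and $0<\zeta\le1$, we find $x$ such that, for all $d'$ on $T$,
\begin{equation}\label{eq:voltage}
\ip xd\ge\tfrac12\|d\|_\cH^2,\qquad
\|d+d'\|_\cH^2\le(1+\zeta)\|d\|_\cH^2+2\ip x{d'}+p\|d'\|_\cH^2 .
\end{equation}
Apply Lemma~\ref{lem:boost}(c) in $\cH$ with $\delta=\zeta/10$ to get a flow $f$ of demand $d$. By part (b), write $J(f)=B_\cH x+g'$ with $\|g'\|_*\le2\delta\|f\|$. Then $\ip xd\ge(1-2\delta)\|f\|^2$, which gives the first inequality. If $f'$ is an optimal flow for $d'$ in $\cH$, then \eqref{eq:smooth} gives
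\begin{align*}
\|f+f'\|^2&\le\|f\|^2+2\ip x{d'}+4\delta\|f\|\|f'\|+(p-1)\|f'\|^2\\
&\le(1+4\delta^2)\|f\|^2+2\ip x{d'}+p\|f'\|^2 .
\end{align*}
The second inequality follows since $(1+4\delta^2)(1-2\delta)^{-2}\le1+\zeta$.

\smallskip\noindent\emph{Step 2: routing.}
Given a routable demand $d_0$ on $T$, we route it in $\cG$ with norm at most $17\alpha\|d_0\|_\cH$. Let $d$ be the demand still to be routed, and take $x$ from Step~1 with $\zeta=1/(32p\alpha^2)$. We have $|Bx|_{\cC_T}\ge\ip xd/\|d\|_\cG\ge\|d\|_\cH/(2\alpha)$. So the oracle for $\cC_T$ answers $Bx$ with a flow $f$ of value $c\ge\|d\|_\cH/(4\alpha)$. Add $(c/p)f$ to the output and subtract its demand from $d$.

By \eqref{eq:voltage}, $\|d\|_\cH^2$ falls by at least $c^2/(2p)$. Hence $\|d\|_\cH$ falls by at least $(c/p)/(16\alpha)$, and the added flows have total norm at most $16\alpha\|d_0\|_\cH$. After $O(p\alpha^2\log m)$ steps, $\|d\|_\cH\le\|d_0\|_\cH/(m^2+1)$. Fact~\ref{fact:Q} routes this remainder with norm at most $\alpha\|d_0\|_\cH$.

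\smallskip\noindent\emph{Step 3: the circulation.}
Adding a vector of $\cK$ to $g$ does not change the query. Replace $g$ by $Q^\top g$, and return $0$ if this is zero. Let $c$ be the value that the oracle for $\cC_T$ attains on $g$, and rescale $g$ so that $c=1$. Then $\nu\le|g|_{\cC_T}\le2$.

Put $t=\lceil8(p+1)(272\alpha)^2\rceil$. For $i=0,\dots,t-1$, let $d_i=B^\top(f_0+\dots+f_{i-1})$, take $x_i$ from Step~1 for $d_i$ with $\zeta=t^{-2}$, and let $f_i$ be the answer of the oracle for $\cC_T$ to
\[
g_i=g-\frac{Bx_i}{2(p+1)} .
\]
If $\ip{g_i}{f_i}\le1/2$, replace $g$ by $g_i$ and $c$ by this value, rescale, and restart the loop. In the original scaling, $c$ starts at no more than $m^2\nu$, at least halves at each restart, and is always at least $\nu/2$. So there are $O(\log m)$ restarts.

In the last run, $\|d_i\|_\cH\le t$, so summing \eqref{eq:voltage} gives $2\sum_i\ip{x_i}{B^\top f_i}\ge\|d_t\|_\cH^2-t(p+1)$. Therefore
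\[
2t\ge\sum_i\ip g{f_i}\ge\frac t2+\frac{\|d_t\|_\cH^2-t(p+1)}{4(p+1)}=\frac t4+\frac{\|d_t\|_\cH^2}{4(p+1)} .
\]
The average $\bar f$ of the $f_i$ thus has $\|\bar f\|\le1$, $\ip g{\bar f}\ge1/4$ and $\|B^\top\bar f\|_\cH\le1/(272\alpha)$. Step~2 gives $f'\in\cC_T$ with the same demand and $\|f'\|\le1/16$. The circulation $\bar f-f'$ has norm at most $17/16$ and value at least $1/8\ge\nu/16$. After normalization this is a $17$-oracle.
\end{proof}

\subsection{Recursive Preconditioning}

The following theorem, proved in Section~\ref{sec:graph}, supplies the graph theoretic part of the algorithm.

\begin{theorem}[Vertex Sparsification]\label{thm:sparsify}
There is an absolute constant $c$ with the following property. Let $\cG$ have $m$ edges and weights in $[1/W,W]$, let $k\ge2$ be an integer, and let $M\ge16mkW$. In time $m(k\log M)^c$ we can compute a set $T$ and an instance $\cH$ such that, with probability at least $1-1/M$:
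\begin{enumerate}
\item $\cH$ has at most $(m/k)\log^cM$ edges, and weights in $[1/W',W']$ for $W'=W(mk\log M)^c$;
\item $\cH$ is a $(\log^cM)$-sparsifier of $(\cG,T)$;
\item $\cS_T$ has a $(k\log M)^c$-oracle that runs in time $m(k\log M)^c$.
\end{enumerate}
\end{theorem}

\begin{theorem}[Recursive Preconditioning]\label{thm:oracle}
For every instance we can construct in time $\Ot(m)$, with probability at least $1/2$, an $18$-oracle for $\cS$ that runs in time $\Ot(m)$. These bounds do not depend on $p$ or on the weights.
\end{theorem}
\begin{proof}
If $p>\max\{2,\log_2m\}$, lower it to that value. This changes the norm by a factor of at most $2$. By Lemma~\ref{lem:range} in Appendix~\ref{app:range}, it then suffices to build a $2$-oracle when $W=m^{O(1)}$.

Set $\log M=C\log^2m$ for a large constant $C$. With $\alpha=\log^cM$, Lemma~\ref{lem:eliminate} makes at most $N=\log^{O(1)}M$ calls, and this bound does not involve $k$. Set $k=\lceil2N\log^cM\rceil$.

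Let $\cG_0=\cG$, and obtain $\cG_{i+1}$ from $\cG_i$ by Theorem~\ref{thm:sparsify}. Then $\cG_i$ has $m_i\le m/(2N)^i$ edges, so the chain reaches an instance without edges after $O(\log m)$ steps. The weight bounds satisfy $W_i\le W(mk\log M)^{ci}$. For large $C$, the hypothesis $M\ge16m_ikW_i$ therefore holds throughout, and all steps succeed with probability at least $1/2$.

Item~3 and Lemma~\ref{lem:boost}(a) give a $2$-oracle for the space $\cS_T$ of $\cG_i$ that runs in time $m_i\log^{O(1)}m$. Lemma~\ref{lem:eliminate} then defines a $2$-oracle for $\cG_i$ from one for $\cG_{i+1}$. One query to $\cG_0$ causes at most $N^i$ queries to $\cG_i$, so it takes time $\sum_iN^im_i\log^{O(1)}m=\Ot(m)$.
\end{proof}

To make $n$ oracle calls all succeed with high probability, answer each with $O(\log(mn))$ independent constructions. Abort those that exceed the time bound, and keep the best answer that lies in $\cS$ and has norm at most one. We can now prove the main results.

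\begin{proof}[Proof of Theorem~\ref{thm:main}]
Each term of $\val$ is at least $-2U^3$, so $\gap(z^{(0)})\le mU^{O(p)}$. Apply Lemma~\ref{lem:step} at $z^{(0)}$. It either certifies $\gap(z^{(0)})<t$ or shows $\gap(z^{(0)})=\Omega(t/p)$.

If it certifies for $t=1/U$, return $z^{(0)}$. Otherwise use binary search over the numbers $t=2^j/U\le mU^{O(p)}$ to find $\Delta$ such that it certifies for $\Delta$ but not for $\Delta/2$. This takes $O(\log(p\log(mU)))$ calls, and $\gap(z^{(0)})\le\Delta\le O(p)\gap(z^{(0)})$. Now apply Corollary~\ref{cor:refine} with accuracy $\epsilon/O(p)$, using Theorem~\ref{thm:oracle} for every call.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:pure} for $p\ge2$]
Put $\omega=s^{-1/p}$. We minimize $\|z/\omega\|_a^a$ for $a=p/2^j,\dots,p/2,p$ in turn, where $p/2^j\in[2,4)$. Each stage starts within a factor $m^{O(1)}$ of its optimum. For the first stage, $(I-Q)z^{(0)}$ is such a point by item~1 of Fact~\ref{fact:Q}.

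Corollary~\ref{cor:refine}, with the current value as $\Delta$, improves the factor to $2$ in $O(a\log m)$ calls. If $z$ is the result and $z^*$ is optimal for the exponent $2a$, then
\[
\|z/\omega\|_{2a}^{2a}\le\|z/\omega\|_a^{2a}\le4\|z^*/\omega\|_a^{2a}\le4m\|z^*/\omega\|_{2a}^{2a}.
\]
So $z$ can start the next stage. In the last stage we continue to the factor $1+\epsilon$. There are $O(p\log(m/\epsilon))$ calls in total.
\end{proof}

The case $p<2$ and Corollary~\ref{cor:small} follow by duality, as shown in Appendix~\ref{app:small}.

\section{Graph Theoretic Preconditioners}\label{sec:graph}

This section proves Theorem~\ref{thm:sparsify}. We work with graphs that have capacities $u$ and lengths. A \emph{routing} is a finite family of walks with nonnegative weights. Its \emph{load} on an edge is the weighted number of traversals in either direction. Its \emph{congestion} is the largest ratio of load to capacity, and its \emph{cost} is the weighted total length of its walks. Its demand is the demand of its net flow.

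\subsection{Partitioning Forests and Choosing Terminals}

The \emph{levels} are the numbers $\tau=1,\frac12,\dots,\tau_0$, where $\frac1{2m}<\tau_0\le\frac1m$. Let $\rho_e=2$ on $E'$ and $\rho_e=\rho$ on $E''$. Define a network $\mathcal N$ on $V$ with one copy $(e,\tau)$ of each edge for each level, of capacity and length
\[
u_{e,\tau}=w_e\tau^{1/\rho_e},\qquad \ell_{e,\tau}=\tau/u_{e,\tau}.
\]
All these numbers lie in $[1/(2mW),W]$. The \emph{scales} are the powers of two in $[1/(2mW),8k^2W]$. We use $O(\log M)$ forests:
\begin{itemize}
\item for each level $\tau$, a maximum-capacity spanning forest $F^\tau$ of the copies of level $\tau$;
\item for each scale $h$, a maximum-capacity spanning forest $F_h$ of the copies of length at most $h$.
\end{itemize}
The \emph{volume} of a vertex set is the sum of its degrees in $\mathcal N$.

\begin{lemma}\label{lem:terminals}
We can find a set $T$ of $O(m\log^2M/k)$ vertices such that, for each of these forests $F$, every component of $F-T$ has volume at most $k$.
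\end{lemma}
\begin{proof}
Root $F$ and scan it from the leaves upwards. Whenever the remaining subtree at a vertex has volume above $k$, put that vertex in $T$ and remove the subtree. The total volume is $O(m\log M)$, so each forest contributes $O(m\log M/k)$ vertices.
\end{proof}

We fix this set $T$ and call its vertices \emph{terminals}.

\subsection{Solving the Local Problem}

\begin{lemma}\label{lem:local}
The space $\cS_T$ has an $O(k^4\log M)$-oracle that runs in time $mk\log^{O(1)}M$.
\end{lemma}
\begin{proof}
Let $p_e=2$ on $E'$ and $p_e=p$ on $E''$, and put $\omega_e(\tau)=\omega_e\tau^{1/p_e}$. This equals $u_{e,\tau}$ in a flow instance and $\tau/u_{e,\tau}$ in a voltage instance. Let $Q_\tau$ be the projection onto $\cS_T$ that Fact~\ref{fact:Q} gives for $G/T$ with weights $\omega(\tau)$.

The forest defining $Q_\tau$ is a maximum spanning forest of $G/T$ for the capacities of level $\tau$, so it is contained in $F^\tau$. Removing the identified vertex thus leaves components of volume at most $k$. Hence each fundamental cycle has at most $2k+1$ edges, and each forest edge lies on at most $k$ fundamental cycles. Every row and column of $Q_\tau$ therefore has at most $K=2k+1$ nonzero entries.

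Define \emph{atoms} $a_{\tau,e}=\omega_e(\tau)Q_\tau\one_e\in\cS_T$. They satisfy $|a_{\tau,e}|\le\omega(\tau)$. Given $g$, choose for each level the $\min\{m,1/\tau\}$ atoms with the largest $|\ip g{a_{\tau,e}}|$. Let $z_\tau$ be their sum, with signs that make these inner products nonnegative. Then $|z_\tau|\le K\omega(\tau)$ and $z_\tau$ has at most $K/\tau$ nonzero entries, so $\|z_\tau\|\le2K^2$. We return $z_\tau/(2K^2)$ for the level attaining $\Gamma=\max_\tau\ip g{z_\tau}$.

It remains to show $|g|_{\cS_T}=O(K^2\log M)\Gamma$. Call $y\in\cS_T$ \emph{flat} if, for some level $\tau$, it has $|y|\le2K\omega(\tau)$ and at most $3K/\tau$ nonzero entries. For such a vector,
\[
\ip gy=\ip g{Q_\tau y}=\sum_e\frac{y_e}{\omega_e(\tau)}\ip g{a_{\tau,e}}\le6K^2\Gamma .
\]
Now let $z\in\cS_T$ have $\|z\|\le1$, so that $\sum_e|z_e/\omega_e|^{p_e}\le1$. At most $1/\tau$ entries have $|z_e|>\omega_e(\tau)$. Set those entries to zero, apply $Q_\tau$, and call the result $y_\tau$. Then $|y_\tau|\le K\omega(\tau)$. Since $Q_\tau z=z$, the vector $y_\tau$ differs from $z$ in at most $K/\tau$ entries, and $y_1=z$. Thus
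\[
z=y_{\tau_0}+\sum_{\tau>\tau_0}(y_\tau-y_{\tau/2})
\]
is a sum of $O(\log M)$ flat vectors.
\end{proof}

\subsection{Routing Through Terminals}

\begin{lemma}\label{lem:detour}
Let $d$ be supported on $T$ with $\|d\|_\cG\le1$. Then $d$ has a routing in $\mathcal N$ of congestion $O(\log M)$ and cost at most $25$, in which every walk joins two terminals and has at most $4k^2$ edges.
\end{lemma}
\begin{proof}
Let $f$ route $d$ with $\|f\|_\fl\le1$. The numbers $t_e=|f_e/w_e|^{\rho_e}$ are at most $1$ and sum to at most $2$. Put $f_e$ on the copy of $e$ with the smallest level $\tau\ge t_e$. This respects the capacity and costs at most $\tau\le2t_e+1/m$. After discarding cycles we have a routing by simple paths between terminals, with congestion at most $1$ and cost at most $5$.

Divide each path into consecutive segments of $k$ edges, with fewer than $k$ edges left at the end. For a segment $\sigma$, let $e_\sigma$ be its edge of least capacity and $v_\sigma$ an endpoint of $e_\sigma$. Let $h_\sigma$ be its largest edge length, rounded up to a scale. The $k+1$ vertices of $\sigma$ are joined in $F_{h_\sigma}$ by edges of capacity at least $u_{e_\sigma}$. They cannot all lie in one component of $F_{h_\sigma}-T$. So there is a path of at most $k$ such edges from $v_\sigma$ to a terminal, meeting $T$ only at its end. The \emph{detour} of $\sigma$ follows this path there and back.

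On each path, take the detour of every $k$-th segment, starting from a uniformly random offset. Cut the resulting walk at the terminals that the detours reach. Each piece has at most $k^2+3k\le4k^2$ edges. Our routing is the average over the offsets.

A detour has length at most $2kh_\sigma\le4k\,\ell(\sigma)$ and is taken with probability $1/k$. So the cost is multiplied by at most $5$. For the congestion, fix $h$ and an edge $e'$ of $F_h$. At most one component of $F_h-T$ touches $e'$. If a detour with $h_\sigma=h$ uses $e'$, then $e_\sigma$ is one of the at most $k$ edges touching that component, and $u_{e_\sigma}\le u_{e'}$. The paths through $e_\sigma$ have total weight at most $u_{e_\sigma}$. So these detours add load at most $k\cdot u_{e'}\cdot2/k=2u_{e'}$. Summing over the scales completes the proof.
\end{proof}

\subsection{Sparsification Algorithm and Error Analysis}

\begin{definition}
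Let $G$ have capacities $u$ and lengths $\lambda$. A capacitated graph $\widehat G$ \emph{embeds} in $G$ with congestion $\kappa$ and length $l$ if the following holds. Each vertex $a$ of $\widehat G$ has a probability distribution $\mu_a$ on $V(G)$, called its \emph{hub}, with $\mu_v=\one_v$ for vertices common to both graphs. Each edge $i=(a,a')$ of $\widehat G$ has a flow $\chi_i$ in $G$, and
\[
B^\top\chi_i=\mu_a-\mu_{a'},\qquad \ip\lambda{|\chi_i|}\le l,\qquad \sum_iu_i|\chi_i|\le\kappa u .
\]
\end{definition}

Embeddings compose by linearity. When the middle graph has unit lengths, the congestions multiply and so do the lengths. We use embeddings only in the analysis and never compute them. Section~\ref{sec:trees} proves the following theorem.

\begin{theorem}[Short Trees]\label{thm:trees}
Let $G$ have positive capacities and positive integer lengths, and let $\beta\ge1$. Suppose that $\beta$, the size $|V|+|E|$, and the ratio of any two capacities are at most $M^{O(1)}$. In time $(|V|+|E|)(\beta\log M)^{O(1)}$ we can compute $t=O(\beta\log M)$ rooted trees of depth $O(\log M)$, each with leaf set $V$. Every tree capacity is $2/t$ times the total capacity of a set of edges of $G$. With probability $1-M^{-C}$, for any desired constant $C$, the union $\widehat G$ of the trees along their leaves satisfies:
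\begin{enumerate}
\item in any routing in $G$ by walks of length at most $\beta$, each walk can be replaced by a convex combination of tree paths with the same ends, without increasing the congestion;
\item $\widehat G$ embeds in $G$ with congestion $\log^{O(1)}M$ and length $\beta\log^{O(1)}M$.
\end{enumerate}
\end{theorem}

Edges of capacity zero are omitted from $\widehat G$. For $\beta\approx k^2$ there are too many trees to give a size reduction, so we apply the theorem twice.

\begin{proof}[Proof of Theorem~\ref{thm:sparsify}]
Item~3 is Lemma~\ref{lem:local}.

\smallskip\noindent\emph{Construction.}
Fix a scale $h$. Keep the edges of $\mathcal N$ of length at most $h$, and give them the integer lengths $\lambda=\lceil4k^2\ell/h\rceil$. Apply Theorem~\ref{thm:trees} with $\beta=8k^2$. Give the resulting union of trees unit lengths, and apply the theorem to it with $\beta=O(\log M)$ equal to twice the largest depth of these trees. This yields $O(\log^2M)$ trees. Keep only the terminals and their ancestors, and call the resulting graph $H_h$. It has $O(|T|\log^3M)$ edges.

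Let $H$ be the union of the graphs $H_h$, sharing only $T$, and give each edge $i$ of $H_h$ the length $\ell_i=h$. Compose the two embeddings at each scale, and note that $\ell\le h\lambda/(4k^2)$. We obtain flows $\chi_i$ in $\mathcal N$ and a number $\Lambda=\log^{O(1)}M$ with
\begin{equation}\label{eq:embed}
\ip\ell{|\chi_i|}\le\Lambda\ell_i,\qquad \sum_iu_i|\chi_i|\le\Lambda u .
\end{equation}
For a flow in $H$ or in $\mathcal N$, and $a\ge1$, put
\[
\|f\|_{(a)}=\Big(\sum_iu_i\ell_i|f_i/u_i|^a\Big)^{1/a}.
\]
Form $\cH$ by replacing each edge $i$ of $H$ with two edges in series. One lies in $E'$ and has $w=u_i^{1/2}\ell_i^{-1/2}$. The other lies in $E''$ and has $w=u_i^{1-1/\rho}\ell_i^{-1/\rho}$. Flows with demand on $T$ in $\cH$ correspond to such flows in $H$, and
\[
\|f\|_\fl^2=\|f\|_{(2)}^2+\|f\|_{(\rho)}^2 .
\]
Each new $w$ is a weighted geometric mean of $u_i$ and $1/\ell_i$. Both of these lie within a factor $W(mk\log M)^{O(1)}$ of $1$. Together with Lemma~\ref{lem:terminals}, this gives item~1. The running time and the failure probability follow from Theorem~\ref{thm:trees}.

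\smallskip\noindent\emph{From $\cG$ to $\cH$.}
Let $\|d\|_\cG\le1$ and take the routing of Lemma~\ref{lem:detour}. A walk whose length is in $(h/2,h]$ has $\lambda$-length at most $8k^2$ at scale $h$. Two uses of item~1 of Theorem~\ref{thm:trees} move all such walks to paths with $O(\log M)$ edges in $H_h$. The resulting flow in $H$ has congestion and cost $O(\log M)$. Hence $\|f\|_{(a)}=O(\log M)$ for every $a\ge1$, and $\|d\|_\cH=O(\log M)$.

\smallskip\noindent\emph{From $\cH$ to $\cG$.}
Let $f$ be a flow in $H$ with demand $d$ supported on $T$. Then $f'=\sum_if_i\chi_i$ has demand $d$ in $\mathcal N$. For each edge $j$ of $\mathcal N$, H\"older's inequality and the second bound in \eqref{eq:embed} give
\[
\Big|\frac{f'_j}{u_j}\Big|^a\le\Lambda^{a-1}\sum_i\frac{u_i|\chi_i(j)|}{u_j}\Big|\frac{f_i}{u_i}\Big|^a .
\]
Multiply by $u_j\ell_j$, sum over $j$, and use the first bound in \eqref{eq:embed}. This gives $\|f'\|_{(a)}\le\Lambda\|f\|_{(a)}$.

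The copy $(e,\tau)$ contributes exactly $|f'_{e,\tau}/w_e|^{\rho_e}$ to $\|f'\|_{(\rho_e)}^{\rho_e}$. So each level of $f'$, viewed as a flow in $\cG$, has norm at most $\Lambda\|f\|_\fl$. Adding the levels gives $\|d\|_\cG\le O(\Lambda\log M)\|d\|_\cH$.

Finally, multiplying the weights $w$ of $\cH$ by a suitable factor $O(\log M)$ turns the two bounds into \eqref{eq:sparsifier}. No constant in the argument depends on $\rho$.
\end{proof}

\section{Decomposing into Trees with Short Embeddings}\label{sec:trees}

This section proves Theorem~\ref{thm:trees}. The trees are built independently. While building one, we \emph{kill} some edges at random, and call the others \emph{live}. Cuts count only live edges, while embeddings may use all edges. The construction has an integer parameter $L\ge2$, fixed in Section~\ref{sec:hierarchy}. Loops are ignored.

A \emph{weighting} is a nonnegative vector $\pi$ on the vertices, and $\pi(X)=\sum_{v\in X}\pi_v$. We work inside a set $S\subseteq V$, and $u^S$ denotes $u$ restricted to the edges of $G[S]$. For $X\subseteq S$, the weighting $\partial_X$ gives each vertex the capacity of its live edges between $X$ and $S\setminus X$. Thus $\partial_X(S)$ is twice the live capacity of the cut.

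\subsection{Short Flows and Random Cuts}

\begin{lemma}\label{lem:flow}
There is a procedure $\textsc{ShortFlow}(S,\sigma,\eta)$, for weightings $\sigma,\eta$ on $S$, that returns a set $X\subseteq S$ and a routing in $G[S]$. The routing has congestion at most $2$ and paths of length at most $2L$. Each vertex $v$ sends at most $\sigma_v$ and receives at most $\eta_v$. The procedure kills each edge $e$ of $G[S]$ with probability at most $2\lambda_e/L$, conditional on the past. Afterwards:
\begin{enumerate}
\item every $v\in S\setminus X$ sends exactly $\sigma_v$, and every $v\in X$ receives exactly $\eta_v$;
\item no path enters $X$, and each live edge $e$ between $X$ and $S\setminus X$ carries $2u_e$ out of $X$.
\end{enumerate}
If $G[S]$ has size $n_S$, there are $O(n_S)$ paths and the running time is $O(Ln_S\log M)$.
\end{lemma}
\begin{proof}
We use blocking flows with relaxed complementary slackness, as in~\cite{GT90}. Replace each live edge of $G[S]$ by two opposite arcs of capacity $2u_e$ and length $\lambda_e$. Add a source with arcs of capacity $\sigma_v$ to the vertices, and a sink with arcs of capacity $\eta_v$ from them, all of length zero. Maintain a flow and integer labels $x$, initially zero, such that each arc $a=(v,v')$ satisfies
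\[
\text{$a$ carries flow}\ \Rightarrow\ x_v-x_{v'}\ge\lambda_a,\qquad
\text{$a$ is unsaturated}\ \Rightarrow\ x_v-x_{v'}\le\lambda_a+1 .
\]
The backward residual arc of $a$ is \emph{admissible} if the first inequality is tight, and the forward residual arc if the second is tight. A phase augments by a blocking flow on the admissible arcs. It then adds one to the labels of all vertices reachable from the source along admissible arcs.

Augmenting creates no admissible arcs, so the sink is never raised. No residual arc leaving the raised set was admissible, so the invariants persist. After the raise, no admissible arc enters the raised set. By induction the admissible graph is acyclic, and a blocking flow takes time $O(n_S\log M)$~\cite{ST83}.

Run $L+2$ phases. Labels drop by at least $\lambda_a$ along every arc that carries flow. So the flow is acyclic and decomposes, in time $O(Ln_S)$, into $O(n_S)$ paths of length at most $L+2$. A vertex with unsent supply has label at least $L+1$. A vertex with unused sink capacity has label at most $1$.

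Choose $j$ uniformly from $\{1,\dots,L\}$ and let $X=\{v\in S:x_v>j\}$. Kill the edges $e=vv'$ across this cut that have $|x_v-x_{v'}|\le\lambda_e+1$. An edge is killed for at most $\lambda_e+1\le2\lambda_e$ values of $j$. Items~1 and~2 follow from the invariants.
\end{proof}

Let $\Delta_\sigma$ be the unsent supply and $\Delta_\eta$ the unused sink capacity. Computing the flow out of $X$ from both sides gives
\begin{equation}\label{eq:cut}
\partial_X(S)\le\sigma(X)-\eta(X)-\Delta_\sigma=\eta(S\setminus X)-\sigma(S\setminus X)-\Delta_\eta .
\end{equation}

\subsection{Well-Linked Separators}

A weighting $\pi$ is \emph{linked} to a distribution $\mu$ with load $A\in\R^E$ and length $l$ if each $v$ in its support has a flow $\chi_v$, with
\[
B^\top\chi_v=\one_v-\mu,\qquad\ip\lambda{|\chi_v|}\le l,\qquad\sum_v\pi_v|\chi_v|\le A .
\]
This property passes to smaller weightings. For a sum of weightings linked to $\mu$, the loads add and the length is the largest of the lengths. Concatenating paths with the flows $\chi_v$ gives the following.

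\begin{fact}\label{fact:attach}
Let $\pi$ be linked to $\mu$ with load $A$ and length $l$. Suppose that in a routing with load $A'$ and walks of length at most $l'$, each $v$ sends $\pi'_v$ and receives at most $\kappa\pi_v$. Then $\pi'$ is linked to $\mu$ with load $\kappa A+A'$ and length $l+l'$.
\end{fact}

The \emph{weighting of a partition} $\cP$ of $S$ gives each vertex the capacity of its live edges in $G[S]$ that join different parts.

\begin{lemma}\label{lem:separator}
Let $|S|\ge2$. With $O(\log^5M)$ calls to \textsc{ShortFlow} on $S$, and $n_S\log^{O(1)}M$ further time, we can partition $S$ into parts of at most $|S|/2$ vertices. With probability $1-M^{-C}$, the weighting of the partition is linked to some distribution with load $O(\log^2M)u^S$ and length $O(L\log^2M)$.
\end{lemma}
\begin{proof}
To \emph{merge} a set $Y$ with $|Y|\le|S|/2$ is to remove its vertices from their parts and make $Y$ one part. If the old weighting is at most $\pi$, the new one is at most $\pi|_{S\setminus Y}+\partial_Y$. Let $R=\Theta(\log^2M)$. Start with the partition into singletons and run the following procedure.
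\begin{enumerate}
\item Let $\pi$ be the current weighting, and keep it fixed until the next visit to this step. If $\pi=0$, stop. Put $\bar\pi=\pi/\pi(S)$.
\item For $i=1,\dots,R$, define a stochastic matrix $P_i$ on the support of $\pi$ as follows.
\begin{enumerate}
\item Draw independent centered Gaussians $\xi_v$ of variance $1/\bar\pi_v$, and let $y=P_{i-1}\cdots P_1\xi$. Using a weighted median $y_0$, split $\pi=\sigma+\eta$ into halves of equal total weight, with $\sigma$ supported on $\{y\le y_0\}$ and $\eta$ on $\{y\ge y_0\}$.
\item Call $\textsc{ShortFlow}(S,\sigma,\eta)$. If $\Delta_\sigma\ge\pi(S)/(1000R)$, merge whichever of $X$ and $S\setminus X$ has fewer vertices, and go to Step~1.
\item The ends of the paths form weighted pairs. Add $O(|S|)$ \emph{fake} pairs of total weight $\Delta_\sigma$, so that the pairs match $\sigma$ to $\eta$ exactly. A step of $P_i$ from $v$ picks an end of a pair at $v$ with probability proportional to its weight, and crosses to the other end with probability $1/2$.
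\end{enumerate}
\item Consider the random walk with steps $P_R,\dots,P_1$. Let $Z$ be the set of $v$ such that $\bar\pi_v\ge1/(100|S|)$ and the walk from $v$ crosses a fake pair with probability at most $1/10$. These probabilities take $R$ sparse matrix-vector products to compute.
\item Call $\textsc{ShortFlow}(S,\pi|_{S\setminus Z},\pi|_Z)$. If $|X|>|S|/2$, merge $S\setminus X$ and go to Step~1. Otherwise merge $X$ and stop.
\end{enumerate}

\noindent\emph{Number of calls.}
In Step~2(b) we have $\Delta_\sigma=\Delta_\eta$. So \eqref{eq:cut} gives $\partial_X(S)\le\pi(Y)-\Delta_\sigma$ for either side $Y$, and merging lowers the total weight by at least $\pi(S)/(1000R)$.

Each $P_i$ preserves $\bar\pi$. A walk started from $\bar\pi$ thus crosses a fake pair with probability at most $1/1000$. By Markov's inequality, $\pi(S\setminus Z)\le\pi(S)/50$. In Step~4, \eqref{eq:cut} gives $\partial_X(S)+\pi(X\cap Z)\le\pi(X\setminus Z)$. Merging $S\setminus X$ therefore leaves weight at most $\pi(X)+\partial_X(S)\le\pi(S)/25$.

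Nonzero total weights differ by a factor of at most $M^{O(1)}$. So Step~1 is visited $O(R\log M)$ times, with at most $R+1$ calls after each visit.

\smallskip\noindent\emph{Mixing.}
This is the analysis of~\cite{KRV09}, with weights. Let $\psi_v$ be row $v$ of $P_{i-1}\cdots P_1$. Put $\|a\|_\pi^2=\sum_va_v^2/\bar\pi_v$ and $\Phi=\sum_v\bar\pi_v\|\psi_v-\bar\pi\|_\pi^2$. Initially $\Phi\le|S|$. Let $\theta_{vv'}$ be the weights of the pairs in round $i$, divided by $\pi(S)$. By convexity and the parallelogram law, the round lowers $\Phi$ by at least
\[
\frac12\sum_{\text{pairs}}\theta_{vv'}\|\psi_v-\psi_{v'}\|_\pi^2 .
\]
Each $y_v-y_{v'}$ is a centered Gaussian of variance $\|\psi_v-\psi_{v'}\|_\pi^2$. With probability $0.99$, all their squares are at most $O(\log M)$ times their variances. Since every pair straddles $y_0$,
\[
\sum_{\text{pairs}}\theta_{vv'}(y_v-y_{v'})^2\ge\sum_v\bar\pi_v(y_v-y_0)^2\ge\operatorname{Var}_{\bar\pi}(y).
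\]
The right side is a nonnegative Gaussian quadratic form with mean $\Phi$ and second moment at most $3\Phi^2$. By the Paley--Zygmund inequality, it is at least $\Phi/2$ with probability at least $1/12$.

So with probability at least $1/20$, conditional on the past, a round either restarts the procedure or multiplies $\Phi$ by $1-\Omega(1/\log M)$. Hence, with probability $1-M^{-C}$, every run that reaches Step~3 ends with $\Phi\le10^{-4}/|S|$. The final rows then satisfy $\|\psi_v-\bar\pi\|_1\le\|\psi_v-\bar\pi\|_\pi\le1/10$ for all $v\in Z$.

\smallskip\noindent\emph{Linking.}
Consider the last run. A random walk that crosses no fake pair is a walk in $G[S]$ of length at most $2LR$. Let $A_v$ be the expected load of these walks from $v$, and let $\psi'_v$ be the subprobability distribution of their ends. By stationarity and the congestion bound in each round, $\sum_v\pi_vA_v\le2Ru^S$.

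For $v\in Z$ we have $\|\psi'_v-\bar\pi\|_1\le1/5$. So for $v,v'\in Z$, the vector $\min\{\psi'_v,\psi'_{v'}\}$ has mass at least $1/2$. Following the walks from $v$ to this common part, and then those from $v'$ backwards, gives a unit flow from $v$ to $v'$. Its load is at most $2(A_v+A_{v'})$ and its length at most $4LR$. Average over $v'$ drawn from $\mu=\pi|_Z/\pi(Z)$. This links $\pi|_Z$ to $\mu$ with load $8Ru^S$ and length $4LR$.

The final weighting is at most $\pi|_Z+\pi|_{S\setminus(Z\cup X)}+\partial_X$. The paths of Step~4 that start outside $X$ send the second term to $Z$. The paths that leave $X$ send the third: of the $2u_e$ units on a live cut edge $e$, start half at each endpoint of $e$. Together these deliver at most $\pi|_Z$. Fact~\ref{fact:attach} completes the proof.
\end{proof}

\subsection{Building the Trees}\label{sec:hierarchy}

\begin{proof}[Proof of Theorem~\ref{thm:trees}]
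We first build one tree. Its nodes are vertex sets. For a node $S$, let $b^S$ give each $v\in S$ the capacity of its edges leaving $S$ that are live when the node is created. The tree edge above $S$ has capacity $b^S(S)$. Some nodes are \emph{clusters}, and these are processed recursively, beginning with the root $V$. Let $D=1+\lceil\log_2|V|\rceil$.

\smallskip\noindent\emph{Construction.}
A cluster $\{v\}$ gets the leaf $v$ as its only child, by an edge of capacity $b^{\{v\}}_v$. For a larger cluster $S$, Lemma~\ref{lem:separator} gives a partition $\cP$ whose weighting $\pi$ is linked to some $\mu'$. Call $\textsc{ShortFlow}(S,\pi,b^S/D)$ to get a set $X$. The children of $S$ are the node $X$ and the \emph{outer} clusters $Y\setminus X$ for $Y\in\cP$. The children of $X$ are the \emph{inner} clusters $Y\cap X$. Empty sets are omitted. There are at most $D$ generations of clusters.

The root has an arbitrary hub. Outer clusters inherit the hub $\mu_S$ of $S$. The node $X$ and the inner clusters get the hub $\mu'$.

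\smallskip\noindent\emph{Boundaries are linked to hubs.}
Suppose that $b^S$ is linked to $\mu_S$ with load $A^S$ and length $l$. At the root this holds with $A^V=0$ and $l=0$. We apply Fact~\ref{fact:attach} to the last call in three ways.
\begin{itemize}
\item The boundary weightings of the outer clusters sum to at most $b^S+(\pi+\partial_X)|_{S\setminus X}$. The paths starting outside $X$, and the final parts of the paths leaving $X$, send the second term to at most $b^S/D$. So the sum is linked to $\mu_S$ with load $(1+1/D)A^S+2u^S$ and length $l+2L$.
\item The boundary weightings of the inner clusters sum to at most $\pi+(b^S+\partial_X)|_X$. Reverse the paths ending in $X$ and the initial parts of the paths leaving $X$. Scaled by at most $D$, they send the second term to at most $D\pi$. So the sum is linked to $\mu'$ with load $O(\log^3M)u^S$ and length $O(L\log^2M)$.
\item The weighting $b^X\le(b^S+\partial_X)|_X$ is linked to $\mu'$ with the bounds of the previous item. Using the paths leaving $X$, it is also linked to $\mu_S$ with load $2A^S+2u^S$ and length $l+2L$.
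\end{itemize}
The clusters of one generation are disjoint. If their total load is at most $\kappa u$, then the total load of the next generation is at most $\big((1+1/D)\kappa+O(\log^3M)\big)u$. Every generation therefore has load $O(\log^4M)u$ and length $O(L\log^2M)$.

\smallskip\noindent\emph{Embedding.}
A tree edge whose ends have the same hub gets the zero flow. The edge above a leaf $v$ gets the flow that links $v$ to the hub of $\{v\}$. For the edge between $X$ and $S$, take the difference of the flows linking $v$ to $\mu_S$ and to $\mu'$, and average over $v$ drawn in proportion to $b^X$. This flow has demand $\mu'-\mu_S$. The tree thus embeds with congestion $O(\log^5M)$ and length $O(L\log^2M)$.

\smallskip\noindent\emph{Routing short walks.}
Each edge of $G$ takes part in $O(\log^6M)$ calls to \textsc{ShortFlow}. Choose $L=\Theta(\beta\log^6M)$ so that it is killed with probability at most $\lambda_e/(8\beta)$. Build $t=\Theta(\beta\log M)$ independent trees and multiply their capacities by $2/t$. This gives item~2 and the running time.

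By a Chernoff bound, with probability $1-M^{-C}$ every edge $e$ is killed in at most $\lambda_et/(2\beta)$ of the constructions. Then \emph{every} walk of length at most $\beta$ keeps all its edges in at least $t/2$ constructions. Spread its weight evenly over the paths between its ends in those trees.

If such a path uses the tree edge above a node $S$, then the walk uses an edge counted in $b^S$. In a routing of congestion $\kappa$, these walks have total weight at most $\kappa\,b^S(S)$. Each puts at most a $2/t$ fraction of its weight on this tree. This proves item~1.
\end{proof}

\appendix

\section{Reducing the Range of the Weights}\label{app:range}

\begin{lemma}\label{lem:range}
For every instance $\cG$ we can build, in time $\Ot(m)$, an instance $\cG'$ of the same type and exponent with at most $2m$ edges and weights in $[1,m^{O(1)}]$. One call to a $2$-oracle for $\cG'$, and $\Ot(m)$ further time, gives a $9$-oracle for $\cG$.
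\end{lemma}
\begin{proof}
Put $\Omega=100m^6$, and let class $E_j$ consist of the edges with $\Omega^j\le\omega_e<\Omega^{j+1}$. Take the vectors of $\cS$ that vanish on all classes below $j$, and let $\cS_j$ consist of their restrictions to $E_j\cup E_{j+1}$. This is the cycle or cut space of a minor $G_j$. For cycles, delete the lower classes and contract the higher ones. For cuts, do the opposite. The nonempty minors are found by sorting and union-find.

Give $G_j$ the weights $\min\{\omega_e,m^2\Omega^{j+1}\}$, and let $\cG'$ be the disjoint union of the $G_j$. Dividing the weights and coordinates of $G_j$ by $\Omega^j$ puts the weights in the stated range. We argue in the unscaled coordinates.

Given a query, replace $g$ by $Q^\top g$, so that $\|g\|_*\le m^2\nu$ with $\nu=|g|_\cS$. Query $\cG'$ with $g_e$ on both copies of each edge $e$. Let $(v^j)_j$ be the answer, and put $v=\sum_jv^j\in\R^E$. We return $Qv/2.04$.

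We use the following decomposition. Every $z\in\cS$ is a positive combination of vectors of $\cS$ with entries in $\{0,\pm1\}$ whose nonzero entries agree in sign with $z$. This is cycle decomposition for $\cC$, and decomposition into level cuts for $\cK$.

\smallskip\noindent\emph{Value.}
Let $z$ attain $\nu$, and let $z^j$ collect the terms of its decomposition whose lowest class is $j$. Then $\|z^j\|_\infty\le\sum_{e\in E_j}|z_e|\le m\Omega^{j+1}$. Restrict each $z^j$ to $G_j$. The result has norm at most $2$ in $\cG'$: copies with unchanged weight contribute at most $\|z\|$, and each of the at most $m$ other copies contributes at most $1/m$. The discarded entries sum to a vector of norm at most $2m^2/\Omega$, so the value drops by at most $2m^4\nu/\Omega\le0.02\nu$. The optimum in $\cG'$ is therefore at least $0.49\nu$. Hence $\ip g{Qv}=\ip gv\ge0.24\nu$.

\smallskip\noindent\emph{Norm.}
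Separating even and odd $j$ gives $\|v\|\le2$. Extend $v^j$ to a vector of $\cS$ that vanishes on the lower classes, and discard the terms of its decomposition that miss $E_j\cup E_{j+1}$. The entries of this extension are at most $\|v^j\|_1\le m^3\Omega^{j+1}$ in absolute value. The sum of the extensions lies in $\cS$ and is within distance $2m^4/\Omega$ of $v$. Hence $\|Qv\|\le2+(m^2+1)\cdot2m^4/\Omega\le2.04$.
\end{proof}

\section{Exponents Below Two}\label{app:small}

Let $1<p<2$, so that $q>2$. Split edges as in Lemma~\ref{lem:step}, and rescale the coordinates, so that the objective becomes
\[
F(z)=\ip gz+\sum_e|z_e|^{p_e}/p_e,\qquad p_e\in\{p,2\}.
\]
We keep writing $\cS$ for the rescaled subspace and $m$ for the number of edges. In these coordinates, Fact~\ref{fact:Q} gives a projection onto $\cS$ with $\|Qz\|_1\le m^2\|z\|_\infty$. With $q_e=p_e/(p_e-1)$, the dual problem is to minimize
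\[
F^*(y)=\sum_e|y_e|^{q_e}/q_e-\ip{y+g}{z^{(0)}}\qquad\text{over }y\in-g+\cS^\perp .
\]
After undoing the scaling, this is Problem~\eqref{eq:problem} with exponent $q$ and with the cycle and cut spaces exchanged. So Corollary~\ref{cor:refine} and Theorem~\ref{thm:oracle} apply to it.

Let $z^*$ minimize $F$. The dual optimum is $-F(z^*)$. For a feasible $y$, put $z_e=|y_e|^{q_e-2}y_e$. Since $\ip{y+g}{z^{(0)}}=\ip{y+g}{z^*}$, the dual gap of $y$ is
\[
\sum_e\Big(\frac{|y_e|^{q_e}}{q_e}+\frac{|z_e^*|^{p_e}}{p_e}-y_ez_e^*\Big)
=\sum_e\int_{z^*_e}^{z_e}(t-z^*_e)(p_e-1)|t|^{p_e-2}\,dt .
\]
Suppose $\|z^*\|_\infty\le Z$ with $Z\ge1$. For $|t|\le2Z$ we have $(p_e-1)|t|^{p_e-2}\ge1/(2qZ)$. So each term is at least $\min\{1,|z_e-z_e^*|\}^2/(4qZ)$. A dual gap of at most $\delta^2/(4qZ)$, with $\delta<1$, thus gives $\|z-z^*\|_\infty\le\delta$. The point $\tilde z=z^{(0)}+Q(z-z^{(0)})$ is then feasible and satisfies
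\begin{equation}\label{eq:recover}
\|\tilde z-z^*\|_1=\|Q(z-z^*)\|_1\le m^2\delta .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:pure} for $p<2$]
Here $g=0$ and all $p_e=p$. Replace $z^{(0)}$ by $(I-Q)z^{(0)}$, and return it if it is zero. Otherwise scale it so that $\|z^{(0)}\|_p=1$. Then $1/(m^2+1)\le\|z^*\|_p\le1$, so we may take $Z=1$, and $y=0$ has dual gap at most $1$. With $\delta=\epsilon/(10m^4)$, \eqref{eq:recover} gives $\|\tilde z\|_p\le(1+\epsilon/5)\|z^*\|_p$, and hence $\|\tilde z\|_p^p\le(1+\epsilon)\|z^*\|_p^p$. Reaching the required dual gap takes $O(q\log(qm/\epsilon))$ oracle calls.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:small}]
After rescaling, the entries of $g$ and $z^{(0)}$ are at most $U^{O(1)}$ in absolute value. Each term of $F$ is at least $-|g_e|^{q_e}$, and is at least $|z_e|^{p_e}/4$ when $|z_e|\ge(4|g_e|)^{q_e-1}$. So $F(z^*)\le F(z^{(0)})$ allows $Z=(mU)^{O(q)}$. The dual gap of $y=-g$ is also at most $(mU)^{O(q)}$, and so is the Lipschitz constant of $F$ within distance $1$ of $z^*$. By \eqref{eq:recover}, some $\delta=(mU)^{-O(q)}$ gives $F(\tilde z)\le F(z^*)+1/U$. This takes $O(q^2\log(mU))$ oracle calls.
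\end{proof}

\end{document}
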